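\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
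\newcommand{\fw}{\mathfrak w}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\ab}{\mathrm{abs}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\area}{area}

\title{A B\'ezout inequality for atypical orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baldi and Urbanik gave an algorithm that computes the finitely many maximal atypical orbit closures in a stratum of translation surfaces. We bound their degrees and their number. For any orbit closure $\cM$ in a stratum of dimension $m$, the maximal atypical suborbit closures of codimension $c$ have total $\kappa_1$-degree at most $m^{30c}$ times that of $\cM$. It follows that the orbit closures of genus $g$ outside the two infinite families of Eskin, Filip and Wright have number and total degree at most $g^{Cg}$, in all ranks and dimensions. Up to the value of $C$ the degree bound is optimal, already for Teichm\"uller curves. The proof combines the Ax--Schanuel theorem with a B\'ezout theorem for invariant subvarieties of a vector field which needs no multiplicity estimate.
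\end{abstract}

\tableofcontents

\section{Introduction}

Let $g\ge2$, and let $\mu=(k_1,\dots,k_n)$ be non-negative integers with sum $2g-2$. The stratum $\Omega\cM_g(\mu)$ parametrizes genus $g$ curves $X$ with distinct labelled points $z_1,\dots,z_n$ and a holomorphic form $\omega$ with divisor $\sum k_iz_i$. Its dimension is
\[ m=2g+n-1 .\]
By the work of Eskin, Mirzakhani, Mohammadi and Filip \cite{EM,EMM,Fi16}, the closures of $\mathrm{GL}_2^+(\R)$-orbits are exactly the irreducible closed algebraic subvarieties which, in period coordinates, are locally finite unions of linear subspaces defined over $\R$. This is the only input from dynamics that we use. Our aim is to determine how large the atypical orbit closures can be as the genus grows.

\subsection{Atypical orbit closures, after Eskin--Filip--Wright and Baldi--Urbanik}

Let $\cN$ be an orbit closure. Its \emph{rank} $r$ is half the dimension of the image of $T\cN$ in $H^1(X,\C)$, and its \emph{degree} $d$ is the degree of the field of definition of $T\cN$. We call $\cN$ \emph{exceptional} unless either $r=d=1$, or $r=1$, $d=2$ and $\cN$ has codimension $2$ in an orbit closure of rank $2$ and degree $1$.

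\begin{thm}[{\cite[Thm. 1.5]{EFW}}]\label{efw}
A stratum contains only finitely many exceptional orbit closures.
\end{thm}

Following Filip \cite[\S5]{Fi24}, Baldi and Urbanik treat this as a statement of Zilber--Pink type. They attach to $\cN$ a variety $E[\cN]$ of dimension $\dim\check D_\cN+r$, where $\check D_\cN$ is the orbit of the Hodge filtration on relative cohomology under the algebraic monodromy group of $\cN$ \cite[\S\S6.1--6.2]{BU}. Define the \emph{defect}
\[ \delta(\cN)=\dim E[\cN]-\dim\cN .\]
In their terminology, a suborbit closure $\cN\subset\cM$ is \emph{atypical} precisely when $\delta(\cN)<\delta(\cM)$.

\begin{thm}[{\cite[Thm. 1.6]{BU}}]\label{bu}
The maximal atypical orbit closures of a stratum form a finite set, which can be computed by an algorithm.
\end{thm}

This responds to Filip's request \cite[Qtn. 5.1.5]{Fi24} for an effective finiteness theorem. It does not say how the size of the output depends on the stratum.

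\subsection{Main results}

The projectivization $\PP\cN$ is a closed substack of $\cM_{g,n}$. Since the word ``degree'' is already in use, we call
\[ \vol(\cN)=\int_{\overline{\PP\cN}}\kappa_1^{\dim\cN-1} \]
the \emph{volume} of $\cN$. Here $\kappa_1$ is the usual ample class on $\Mbar_{g,n}$, which is proportional to the Weil--Petersson class. The following notion is modelled on \cite{HP}.

\begin{defn}
An orbit closure $\cN\subset\cM$ is \emph{optimal in $\cM$} if $\delta(\cN)<\delta(\cN')$ for every orbit closure $\cN'$ with $\cN\subsetneq\cN'\subset\cM$.
\end{defn}

If $\cN$ is maximal among the atypical suborbit closures of $\cM$, then it is optimal, because $\delta(\cN')\ge\delta(\cM)>\delta(\cN)$. Exceptional orbit closures are also optimal (Proposition \ref{typical}).

\begin{thm}[B\'ezout inequality]\label{main}
Let $\cM$ be an orbit closure in a stratum of dimension $m$, and let $c\ge1$. Then
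\[ \sum_{\cN}\vol(\cN)\le m^{30c}\vol(\cM), \]
where $\cN$ runs over the optimal suborbit closures of $\cM$ of codimension $c$.
\end{thm}

Thus atypical orbit closures obey the bound they would satisfy if they were cut out by equations of degree polynomial in $m$. Below, $C$ denotes an effectively computable absolute constant whose value may change between statements.

\begin{thm}\label{absolute}
\begin{enumerate}
\item An orbit closure $\cM$ has at most $m^{Cm}\vol(\cM)$ optimal suborbit closures.
\item In a component of a stratum, the optimal orbit closures, and in particular the maximal atypical ones, have number and total volume at most $m^{Cm}$.
\item The exceptional orbit closures of genus $g$ without marked points (all $k_i\ge1$) have number and total volume at most $g^{Cg}$.
\end{enumerate}
\end{thm}

The order of growth cannot be lowered. By the \emph{area} of a Teichm\"uller curve we mean the hyperbolic area of $\mathbb H/\Gamma$, where $\Gamma$ is the Veech group. For this purpose the zeros are not labelled.

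\begin{thm}[Sharpness]\label{sharp}
The total area of the exceptional Teichm\"uller curves of genus $g$ lies between $g^{g/2-o(g)}$ and $g^{Cg}$. The same holds for the total volume in Theorem \ref{absolute}(3).
\end{thm}

\begin{rem}
With labelled zeros the count in Theorem \ref{absolute}(3) is sharp as well, for a simple reason. For $g\ge3$ the hyperelliptic involution can pair $2g-2$ simple zeros in $(2g-3)!!$ ways, and these give distinct orbit closures of rank $g$. We do not know the true growth of the count when the labels are forgotten. We also do not treat the second half of Filip's question, on discriminants and lattice indices. No attempt was made to optimize the exponent $30$.
\end{rem}

\subsection{The strategy}

The period torsor used in \cite{BU} has dimension of order $m^2$, and a B\'ezout argument there would have an exponent of at least that order. We work instead on the projectivized tangent bundle $P$ of $\cM$, which has dimension less than $2m$.
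\begin{enumerate}
\item[I.] The straight lines $t\mapsto\omega+tv$ in period coordinates foliate $P$ by curves. We show that this foliation has degree polynomial in $m$.
\item[II.] In a fixed tensor construction of rank $O(m^4)$, consider the flat tensors that stay in $F^0$ along a line. They solve a linear system, so the loci where they jump are defined without new variables.
\item[III.] These jump loci are invariant under the foliation. We bound the degree of a component of codimension $c$ using only $c-1$ derivatives of the equations.
\item[IV.] Using Ax--Schanuel, we show that the tangent bundle of an optimal $\cN$ extends to a flat bundle on a component of a jump locus. The ordinary B\'ezout theorem then bounds $\cN$ inside that component.
\end{enumerate}

\subsection{Related works}

The use of the Ax--Schanuel theorem \cite{BCFN,BT} for the finiteness of orbit closures is due to Baldi and Urbanik. They note in \cite[\S3.2.1]{BU} that degree bounds can be extracted from their Noetherian induction once coordinates are chosen, and they prove a uniform geometric Zilber--Pink theorem in \cite{BU2}. For subvarieties of Shimura varieties, Binyamini and Daw \cite{BD} obtain degree bounds from multiplicity estimates. The closest precedent for Step III is Binyamini's differential B\'ezout theorem \cite{Bi17} (see also \cite{Bi14}). Its constant grows like $N^{N^2/2}$ in dimension $N$, which is too fast for Theorem \ref{sharp}. Step II is a tensorial variant of the Hodge--Teichm\"uller planes of Matheus and Wright \cite{MW}.

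Effective finiteness and classification are known in particular cases, see for instance \cite{BHM} and the recent papers \cite{Lee,SY}. We know of no published bound that is explicit in the genus and covers all atypical orbit closures.

\subsection{Outline of paper}

Section \ref{s:bez} contains the general B\'ezout theorem. Section \ref{s:mon} describes the monodromy of orbit closures in the form we need. Steps I--III are carried out in \S\ref{s:fol}, and Step IV in \S\ref{s:opt}, where Theorem \ref{main} is proved. Theorems \ref{absolute} and \ref{sharp} are deduced in \S\ref{s:abs}. Theorems \ref{efw} and \ref{bu} are not used.

\section{A B\'ezout theorem for invariant subvarieties}\label{s:bez}

\subsection{Preliminary definitions}

Let $Y$ be an irreducible complex projective variety with a nef line bundle $A$. For a locally closed irreducible $R\subset Y$ put $\deg_AR=A^{\dim R}\cdot\overline R$. For an integer $a\ge0$, a vector bundle $G$ is \emph{$a$-bounded} if $G\otimes A^a$ is nef. By the standard properties of nef bundles \cite[\S6.2]{La}, this passes to quotients and extensions, bounds add under tensor products, and $\bigwedge^jG$ is $ja$-bounded. An ideal sheaf is \emph{$a$-bounded} if it is a quotient of an $a$-bounded bundle.

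Let $\fa\ne0$ be an ideal sheaf. An irreducible subvariety $R\subset V(\fa)$ of codimension $c$ in $Y$ is \emph{distinguished} if the blow-up of $\fa$ has a fibre of dimension $c-1$ over the generic point of $R$. Equivalently, the ring $\bigoplus_k\fa^k/\fm\fa^k$ has dimension $c$, where $(\cO_{Y,R},\fm)$ is the local ring of $R$. This dimension is always at most $c$. Irreducible components of $V(\fa)$ are distinguished. The next lemma is the refined B\'ezout theorem in the form of \cite[Prop. 3.1]{EL}.

\begin{lem}\label{bezout}
If $\fa$ is $a$-bounded, its distinguished subvarieties of codimension $c$ satisfy $\sum\deg_AR\le a^c\deg_AY$.
\end{lem}

\begin{proof}
Let $E$ be the exceptional divisor of the blow-up and $N=\dim Y$. The class $A'=aA-E$ is nef, being a quotient of a nef bundle, and it is ample on fibres. Each $R$ is the image of a component $E_R$ of $E$. Hence
\[ a^cA^N\ge(a^cA^c-A'^c)A^{N-c}\ge E\,A'^{c-1}A^{N-c}\ge\sum_RE_R\,A'^{c-1}A^{N-c}\ge\sum_R\deg_AR. \qedhere\]
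\end{proof}

\subsection{Derivations}

Let $\cK$ be a line bundle and $\xi:\cO_Y\to\cK$ a non-zero derivation. We also write $\xi$ for the vector field obtained from a local trivialization of $\cK$. The operators $\sum_{j\le k}f_j\xi^j$ form an $\cO_Y$-bimodule $\cD_k$, with $\cD_j/\cD_{j-1}\cong\cK^{-j}$. If $\mathcal V$ is a bundle with a connection along $\xi$, any linear map $G\to\mathcal V$ extends to a linear map $\cD_k\otimes G\to\mathcal V$, whose image is generated by the derivatives of order at most $k$. The filtration by order shows:
\begin{equation}\label{jets}
\text{if $G$ is $a$-bounded and $\cK^{-1}$ is $b$-bounded, then $\cD_k\otimes G$ is $(a+kb)$-bounded.}
\end{equation}
For an ideal sheaf $\fa$ put $\fa_k=\cD_k\fa$ and $\fa_\infty=\bigcup_k\fa_k$. By Taylor's formula, a smooth point lies in $V(\fa_\infty)$ if and only if its trajectory stays in $V(\fa)$.

A very large $k$ may be needed before a component of $V(\fa_\infty)$ becomes a component of $V(\fa_k)$. It becomes distinguished much earlier.

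\begin{lem}\label{spread}
An irreducible component $R$ of $V(\fa_\infty)$ of codimension $c\ge1$ is distinguished for $\fa_{c-1}$.
\end{lem}

\begin{proof}
We work in the local ring of $R$, with maximal ideal $\fm$ and residue field $K$. In a Noetherian $\Q$-algebra, the minimal primes of an ideal stable under a derivation are again stable \cite{Se}. The ideal $I=\fa_\infty$ is $\fm$-primary and $\xi$-stable, so $\xi\fm\subset\fm$. Hence $\xi$ acts on the $c$-dimensional graded ring $\bigoplus_kI^k/\fm I^k$. It also acts on the quotient by a minimal prime, which we choose so that this quotient has dimension $c$. Let $K_\infty$ be the fraction field of the quotient. It has transcendence degree $c$ over $K$.

Let $K_j\subset K_\infty$ be generated over $K$ by the image of $\fa_j$ in degree one. Then $K_{j+1}$ is generated by $K_j$ and $\xi K_j$, and $\bigcup_jK_j=K_\infty$. The image of $\fa$ is non-zero, since its derivatives span the image of $I$. A non-zero element of degree one is transcendental over $K$, so $K_0$ has transcendence degree at least $1$.

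If $K_{j+1}$ is algebraic over $K_j$, then the algebraic closure of $K_j$ in $K_\infty$ is $\xi$-stable, and so equals $K_\infty$. The transcendence degree therefore increases at each step until it reaches $c$, and $K_{c-1}$ has transcendence degree $c$. But $K_{c-1}$ is the fraction field of a quotient of $\bigoplus_k\fa_{c-1}^k/\fm\fa_{c-1}^k$. Hence this ring has dimension $c$.
\end{proof}

Combining \eqref{jets} with the two lemmas gives the following.

\begin{thm}\label{diffbez}
If $\fa$ is $a$-bounded and $\cK^{-1}$ is $b$-bounded, then the irreducible components of $V(\fa_\infty)$ of codimension $c\ge1$ satisfy
\[ \sum\deg_AR\le\bigl(a+(c-1)b\bigr)^c\deg_AY .\]
\end{thm}

\section{Monodromy of orbit closures}\label{s:mon}

\subsection{Notations and recollections}

Fix a normal projective variety $\overline M$ with a finite surjective map to $\Mbar_{g,n}$ which is \'etale over $\cM_{g,n}$ \cite[Ch. XVI]{ACG}. Let $M$ be the preimage of $\cM_{g,n}$.

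For a pointed curve $(X,Z)$ let $H=H^1(X,Z;\C)$. Let $W$ be the kernel of $H\to H^1(X,\C)$, and let $F\subset H$ be the space of holomorphic forms. The mixed Hodge structure is given by the decomposition
\[ H=F\oplus\overline F\oplus W .\]
The cup product $\langle\,,\rangle$ is an alternating form on $H$ with radical $W$, and $F$ is isotropic. Let $\fg\subset\End H$ be the Lie algebra of endomorphisms that kill $W$ and preserve the form. It is an extension of $\fsp=\fsp(H/W)$ by $\fw=\Hom(H/W,W)$, and $F^0\fg$ is the stabilizer of $F$. For a subspace $\fh\subset\fg$ we write $\fh\cdot F$ for its image in $\Hom(F,H/F)=T_F\Gr(g,H)$.

Let $S$ be an irreducible normal variety with a morphism to $M$. We denote by $\bH_S$ the identity component of the Zariski closure of the monodromy of $H$ on $S$, and by $\fh_S\subset\fg$ its Lie algebra. They do not change under dominant maps of normal varieties. We use three results on admissible variations of mixed Hodge structures. For normal $S$ the first two are applied on a resolution.
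\begin{enumerate}
\item[(M1)] At every point, $\fh_S$ is a mixed Hodge substructure of $\fg$ defined over $\Q$, and its image $\fh_S^\ab$ in $\fsp$ is semisimple \cite{De71,An}.
\item[(M2)] The period map $F:\widetilde S\to\Gr(g,H)$ on the universal cover takes values in a single $\bH_S$-orbit $\check D_S$. This follows from the theorem of the fixed part; see \cite{An} and \cite[\S4.6]{BU}.
\item[(M3)] (Ax--Schanuel, \cite{BCFN,BT}.) Suppose that $S$ is smooth and that the Zariski closure of its monodromy is connected. Let $Q\to S$ be the algebraic $\bH_S$-torsor of isomorphisms $H_s\to H_{s_0}$ given by parallel transport followed by an element of $\bH_S$. If an irreducible germ of a horizontal analytic curve in $Q$ has Zariski dense image in $S$, then its Zariski closure has dimension at least $\dim\bH_S+1$.
\end{enumerate}
For an orbit closure $\cN$, the symbols $\bH_\cN,\fh_\cN,\check D_\cN$ refer to a component of the normalization of the preimage of $\PP\cN$ in $M$. This normalization is smooth and carries the local system $T\cN\subset H$. In period coordinates $\omega$ lies in $F$ at every point. Differentiating in the direction $v$ gives
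\begin{equation}\label{taut}
dF(v)\,\omega\equiv v\pmod F .
\end{equation}

\subsection{Blocks}

For $u,w\in H$ define $u\odot w\in\fg$ by $x\mapsto\langle x,u\rangle w+\langle x,w\rangle u$. For $a\in\fg$ we have
\begin{equation}\label{bracket}
[a,u\odot w]=au\odot w+u\odot aw .
\end{equation}
For a subspace $T$, let $T\odot T$ be the span of the $u\odot w$ with $u,w\in T$. Note that $(T\odot T)x=T$ whenever $x\notin T^\perp$.

\begin{defn}
A \emph{block} for $S$ is a non-isotropic $\fh_S$-invariant subspace $T\subset H$ with $T\odot T\subset\fh_S$.
\end{defn}

\begin{lem}\label{blocks}
\begin{enumerate}
\item If $\Lambda$ is a non-isotropic subspace with $\Lambda\odot\Lambda\subset\fh_S$, then the span of $\bH_S\Lambda$ is a block.
\item Distinct blocks are orthogonal. In particular there are at most $g$ blocks.
\item Every block $T$ is defined over $\R$, and $T=(T\cap F)\oplus(T\cap\overline F)\oplus(T\cap W)$.
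\end{enumerate}
\end{lem}

\begin{proof}
(1) For $u,w$ in the irreducible set $\bH_S\Lambda$, the algebra $\fh_S$ contains $[u\odot u,w\odot w]=4\langle w,u\rangle\,u\odot w$. Thus it contains $u\odot w$ for general such pairs, hence for all of them.

(2) If $x\in T'$ is not orthogonal to $T$, then $T=(T\odot T)x\subset T'$. By symmetry $T=T'$.

(3) By (M1), the torus acting on $F,\overline F,W$ with weights $1,-1,0$ normalizes $\fh_S$. It preserves the form, so it permutes the finitely many blocks, and therefore fixes each of them. This gives the decomposition. As $T$ is not isotropic, it contains some $0\ne\alpha\in F$. Since $\langle\alpha,\bar\alpha\rangle\ne0$, the blocks $T$ and $\overline T$ coincide.
\end{proof}

The next lemma is essentially known from \cite{Wr,AEM,Fi16,EFW}. We prove it because we need to control the action of the monodromy on all of $H$.

\begin{lem}\label{tangent}
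The tangent space $T$ of an orbit closure $\cN$ is a block for $\cN$.
\end{lem}

\begin{proof}
Fix $\omega\in\cN$. Then $\bar\omega\in T$. By (M1) and (M2), the derivative of the absolute Hodge filtration in the direction $\bar\omega$ is given by an element $\theta\in\fh_\cN^\ab$ of type $(-1,1)$. By the Ahlfors--Rauch formula (see \cite[\S2]{Fo}), the corresponding symmetric form on $F$ is a non-zero multiple of $\int_X(\alpha/\omega)(\beta/\omega)\,|\omega|^2$. For $\alpha=\beta$ of Hodge norm one, this integral has modulus at most one. Equality forces $(\alpha/\omega)^2$ to have constant argument, so it holds exactly when $\alpha\in\C\omega$.

Diagonalizing the form in an orthonormal basis $(\alpha_j)$, we get $\theta=\sum\lambda_j\,\bar\alpha_j\odot\bar\alpha_j$ with $\alpha_1\in\C\omega$ and $|\lambda_1|>|\lambda_j|$ for $j>1$. The summands are eigenvectors of $\operatorname{ad}[\theta,\bar\theta]$, with eigenvalues a fixed non-zero multiple of $|\lambda_j|^2$. Hence $\fh_\cN^\ab$ contains $\bar\omega\odot\bar\omega$, its conjugate, and the $\mathfrak{sl}_2$ they generate.

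Lift this subalgebra to $\mathfrak l\subset\fh_\cN$ by Levi's theorem. As an $\mathfrak l$-module, $H$ is the sum of a standard module $\Lambda$ and the trivial module $\Lambda^\perp$, so $\mathfrak l=\Lambda\odot\Lambda$. Moreover $\Lambda=\mathfrak l\,\omega\subset T$, and $\Lambda$ meets $\omega+W$. By Lemma \ref{blocks}(1) and (3), the span of $\bH_\cN\Lambda$ is a block contained in $T$ and containing $\omega$. Now let $\omega$ vary in an open subset of $T$. There are finitely many blocks, so one of them equals $T$.
\end{proof}

By the lemma, evaluation at $\omega$ maps $\fh_\cN\cdot F$ onto $(T+F)/F$, which has dimension $\dim\cN-r$. Therefore, at every point of $\cN$,
\begin{equation}\label{defect}
\delta(\cN)=\dim\Theta_\cN,\qquad \Theta_\cN=\{\theta\in\fh_\cN\cdot F:\ \theta\omega=0\}.
\end{equation}

\subsection{Typical inclusions}

The following is the counterpart of the case analysis in \cite{EFW} and \cite[\S5.1]{Fi24}.

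\begin{prop}\label{typical}
An exceptional orbit closure is optimal in every orbit closure containing it.
\end{prop}

\begin{proof}
Suppose $\cN\subsetneq\cN'$ and $\delta(\cN')\le\delta(\cN)$. At a general point $\omega\in\cN$, and on a suitable branch of $\cN'$, we have tangent spaces $T\subsetneq T'$ and an inclusion $\fh_\cN\subset\fh_{\cN'}$. By \eqref{defect}, $\Theta_\cN=\Theta_{\cN'}$. Let $\Pi$ be the span of $\omega$ and $\bar\omega$. For $\sigma\in\operatorname{Aut}\C$, the spaces $\sigma T$ and $\sigma T'$ are blocks for $\cN$ and $\cN'$ respectively. We claim that
\begin{equation}\label{claim}
\sigma T'\cap\Pi^\perp\subset\sigma T\quad\text{if $r\ge2$ or $\sigma T\ne T$.}
\end{equation}
In either case there is $0\ne\alpha\in F\cap\sigma T\cap\Pi^\perp$. For $w\in\sigma T'\cap\Pi^\perp$, the element $\bar\alpha\odot w\in\fh_{\cN'}$ kills $\omega$, so it lies in $\fh_\cN+F^0\fg$. Applying it to $\alpha$ gives $w\in\sigma T+F$. The same argument for $\bar w$ gives $w\in\sigma T+\overline F$. Hence $w\in\sigma T$ by Lemma \ref{blocks}(3).

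If $r\ge2$, then \eqref{claim} with $\sigma=1$ gives $T'=T$, which is absurd. So $r=1$. Suppose $d>1$, and take any $\sigma$ with $\sigma T\ne T$. Then $\sigma T=\sigma T'\cap\Pi^\perp$. As $\sigma T\ne\sigma T'$, the block $\sigma T'$ is not orthogonal to $T'$, so it equals $T'$. Thus $T'\cap\Pi^\perp$ is the only conjugate of $T$ other than $T$, and $T'=\Pi\oplus\sigma T=T+\sigma T$. It follows that $d=2$, that $\cN$ has codimension $2$ in $\cN'$, and that $\cN'$ has rank $2$ and degree $1$. So $\cN$ is not exceptional.
\end{proof}

\subsection{One tensor construction for all monodromy groups}

Let $\fe\subset\End H$ consist of the endomorphisms $b$ that kill $W$ and act on $H/W$ by a scalar $\chi(b)$. Thus $\fe/\fw=\C$, and $[a,b]=\chi(b)a$ for $a\in\fw$. Put
\[ V=\End(\fsp)\oplus\fsp\oplus\Hom(\fe,\fw),\qquad q=\dim V .\]
This is a $\fg$-module and a mixed Hodge structure. Since $\dim\fg\le m(m+1)/2$ and $m\ge4$, we have $q\le\dim\fg\,(\dim\fg+1)\le m^4/2$.

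\begin{lem}\label{tensor}
Let $\fh=\fh_S$, taken at some point of $S$. There is an $\fh$-invariant $\tau\in F^0V$ such that every $a\in\fg$ with $a\tau\in F^0V$ lies in $\fh+F^0\fg$.
\end{lem}

\begin{proof}
Let $\varpi\in\End(\fsp)$ be the orthogonal projection onto $\fh^\ab$ for the trace form. Let $y\in\fsp$ act by $1$ on $F$ and by $-1$ on $\overline F$. It normalizes $\fh^\ab$, so $y_0=y-\varpi y$ centralizes $\fh^\ab$. Both $\varpi$ and $y_0$ are $\fh$-invariant and of type $(0,0)$.

Let $\fu=\fh\cap\fw$, and let $\fu'$ be its orthogonal complement in the polarized Hodge structure $\fw$. The algebra $\fh$ acts on $\fe/\fu$ through the semisimple algebra $\fh^\ab$, so $\chi$ is non-zero on the invariants. The invariants form a mixed Hodge substructure. By strictness there is $\epsilon\in F^0\fe$, invariant modulo $\fu$, with $\chi(\epsilon)=1$. Let $\rho(b)$ be the $\fu'$-component of $b-\chi(b)\epsilon$. Then $\rho\in F^0\Hom(\fe,\fw)$ is $\fh$-invariant. We take $\tau=(\varpi,y_0,\rho)$.

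Suppose $a\tau\in F^0V$. We may modify $a$ by elements of $\fh+F^0\fg$. First arrange that its image $a'\in\fsp$ has type $(-1,1)$. Then $[\operatorname{ad}a',\varpi]$ and $[a',y_0]$ have type $(-1,1)$ and lie in $F^0$, so they vanish. Hence $a'$ normalizes $\fh^\ab$, and $-2a'=[y,a']=[\varpi y,a']\in\fh^\ab$. So we may assume $a\in\fw$. Then $(a\rho)(\epsilon)=-\rho(a)$ lies in $F^0\fw$, which means that $a\in\fu+F^0\fw$.
\end{proof}

\section{The foliation by straight lines}\label{s:fol}

Fix an orbit closure $\cM$, and let $B$ be a connected component of the normalization of the preimage of $\PP\cM$ in $M$. Let $P\to B$ be the bundle of lines in $T\cM$. It is smooth of dimension $2\dim B$, and its points are pairs $([\omega],[v])$. On the $\mathbb G_m^2$-torsor $\widehat P\to P$ of pairs $(\omega,v)$, period coordinates define the local flow
\begin{equation}\label{flow}
(\omega,v)\mapsto(\omega+tv,v).
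\end{equation}

\subsection{Positivity}

We write $\pi$ for the universal stable curve, $K_\pi$ for its dualizing sheaf, $\EE=\pi_*K_\pi$, $\lambda=c_1(\EE)$, and $\Delta$ for the boundary divisor. We use the following standard facts \cite[Chs. XIII, XIV, XVII]{ACG}. The bundle $\EE$ and the classes $\kappa_1,\psi_i$ are nef, and $\kappa_1=12\lambda+\sum\psi_i-\Delta$. The class $\kappa_1-\psi_i$ is the pullback of $\kappa_1$ under the map forgetting $z_i$. On $\Mbar_g$ the class $\kappa_1-\lambda=11\lambda-\Delta$ is nef \cite{CH}. It follows that on $\Mbar_{g,n}$
\begin{equation}\label{nef}
\kappa_1-\psi_i,\qquad\kappa_1-\lambda,\qquad(11+n)\kappa_1-\Delta\qquad\text{are nef.}
\end{equation}
Note that $11+n\le3m$, and that $\EE^\vee\otimes\det\EE=\bigwedge^{g-1}\EE$ is nef.

With $Z=\sum z_i$, the canonical extension of $H$ to $\Mbar_{g,n}$ is
\[ \overline H=R^1\pi_*[\cO(-Z)\to K_\pi].\]
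Its connection has logarithmic poles with nilpotent residues, and it has a filtration with graded pieces $W\otimes\cO$, $\EE$, $\EE^\vee$. Consider a sub-local system of $H$ on a variety over $M$. On a smooth projective model over $\overline M$ with normal crossing boundary, it extends to a subbundle of $\overline H$ \cite{De70}. The residues are nilpotent, so this subbundle has vanishing rational Chern classes \cite[App. B]{EV}.

Let $\overline P$ be the normalization of the closure of the image of $P$ in the bundle of lines $\PP(\overline H)$ over $\overline M$. It is a compactification of $P$. Put $\zeta=c_1(\cO(1))$ and
\[ A=\zeta+2\kappa_1 .\]
The class $\zeta+\kappa_1$ is nef, since $\cO(1)$ is a quotient of $\overline H^\vee$. So $A$, $A-\kappa_1$ and $A-\zeta$ are nef. Consequently $\overline H$, $\EE$, $\EE^\vee$, $\cO(-1)$ and $\psi_i^{-1}$ are $1$-bounded, and $\cO(-\Delta)$ is $3m$-bounded.

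Let $e=\dim B$. The vanishing of Chern classes gives $\zeta^{e+1}=0$ on a model of $P$, and therefore
\begin{equation}\label{degP}
\deg_AP=2^e\binom{2e}{e}\deg_{\kappa_1}B .
\end{equation}

\subsection{Extension to the boundary}

Taking the leading coefficient at $z_1$ identifies the line $\C\omega$ with the fibre of $L=\psi_1^{k_1+1}$.

\begin{lem}\label{extend}
The inclusion $\C\omega\subset H$ extends to a map $L(-m\Delta)\to\overline H$ on $\overline P$. The flow \eqref{flow} induces a derivation $\xi:\cO_{\overline P}\to\cK$, where
\[ \cK^{-1}=\cO(-1)\otimes L^{-1}(-m\Delta) \]
is $4m^2$-bounded. The connection on $\overline H$ is regular along $\xi$.
\end{lem}

\begin{proof}
The bound is $1+(k_1+1)+3m^2\le4m^2$. Put $Z_\mu=\sum k_iz_i$. The subcomplex $[\cO(-Z-Z_\mu)\to K_\pi(-Z_\mu)]$ is quasi-isomorphic to the complex defining $\overline H$. This gives a map $\iota:\overline H\to R^1\pi_*\cO(-Z-Z_\mu)$. The Kodaira--Spencer class of the tangent vector $v$ at $\omega$ is $\iota(v)/\omega\in H^1(X,T_X(-Z))$, up to sign. Indeed, by Cartan's formula, a deformation in the stratum with \v Cech cocycle of vector fields $(\eta_{ab})$ changes the periods by a class whose component in $\cO(-Z-Z_\mu)$ is $(\omega(\eta_{ab}))$.

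As $\overline P$ is normal, it suffices to check the assertions at a general point of a boundary divisor. Let $f$ be a local equation of $\Delta$, and let $\omega$ correspond to a local generator of $L$. We claim that $f^m\omega$ and $f^m/\omega$ are regular sections of $K_\pi(-Z_\mu)$ and of its inverse.

Restrict to a transverse disc with coordinate $t$. The nodes $\nu$ of the central fibre have equations $xy=t^{\ell_\nu}$, and $\operatorname{ord}_tf=\sum\ell_\nu$. We have $\operatorname{div}\omega=Z_\mu+\sum a_iX_i$, where the $X_i$ are the components of the central fibre, and $a_i=0$ for the component containing $z_1$. At a node with branches $\{y=0\}\subset X_i$ and $\{x=0\}\subset X_{i'}$, the form $\omega$ is a unit times $t^{a_i}x^j\,dx/x$ for some integer $j$. Thus $a_{i'}-a_i=j\ell_\nu$, and the exponent on the other branch is $-j$.

Suppose $j>0$, and let $X'$ be the union of the components $X_h$ with $a_h\le a_i$. Add the degrees of the divisors of the sections $t^{-a_h}\omega|_{X_h}$ over $X'$. The nodes interior to $X'$ cancel, and the nodes leaving $X'$ contribute positively. Since $K_\pi(Z)$ is ample on the fibre, we get $j\le\deg K_\pi|_{X'}\le2g-2+n\le m$. Following a path in the dual graph gives $|a_i|\le m\operatorname{ord}_tf$ for all $i$. This proves the claim, and with it the first assertion.

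By the claim, $\iota(v)/\omega$ extends to a map from $\cK^{-1}$ to the pullback of $R^1\pi_*K_\pi^{-1}(-Z)$, which is the logarithmic tangent bundle of $\Mbar_{g,n}$. Hence the connection is regular along $\xi$. Since $[v]$ is parallel along the flow, $\xi$ is the horizontal lift of this map. So $\xi$ pairs regularly with all logarithmic $1$-forms pulled back from $\PP(\overline H)$ over $\Mbar_{g,n}$. The map from $\overline P$ to this space is finite, and $f$ is a unit times a power of $t$. These forms therefore generate the logarithmic cotangent bundle of $\overline P$ at our general point, and $\xi$ is regular there.
\end{proof}

\subsection{Jump loci}

For $p=([\omega],[v])\in P$, let $\cE(p)\subset V$ be the space of tensors whose parallel transport along $\omega+tv$ lies in $F^0V$ for all small $t$. By analytic continuation, $\cE$ is parallel along the flow. For $0\le s\le q$ put
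\[ J_s=\{p\in P:\ \codim\cE(p)\le s\},\qquad J_{-1}=\emptyset,\qquad D=2m^{10}.\]

\begin{prop}\label{jump}
The set $J_s$ is Zariski closed and invariant under the flow, and $\cE$ is an algebraic subbundle on $J_s\setminus J_{s-1}$. The components of $J_s$ of codimension $c$ satisfy $\sum\deg_AR\le D^c\deg_AP$.
\end{prop}

\begin{proof}
Let $\overline V$ be the extension of $V$ built from $\overline H$, and let $G\subset\overline V^\vee$ be the annihilator of $F^0\overline V$. Both $G$ and $\overline V$ have filtrations whose graded pieces are direct summands of bundles $\EE^{\otimes i}\otimes(\EE^\vee)^{\otimes j}$ with $i+j\le4$. So they are $4$-bounded.

Consider the maps $\phi_k:\cD_k\otimes G\to\overline V^\vee$. By Taylor's formula, $\cE(p)$ is the annihilator of the union of their images at $p$. The image sheaves stabilize by Noetherianity, which gives the first sentence.

Along a trajectory, the generic rank of $\phi_k$ increases strictly with $k$ until its image is parallel. So the generic rank of $\phi_q$ along the trajectory equals $\codim\cE$. Hence $J_s=V(\fa_\infty)\cap P$, where $\fa$ is the ideal of $(s+1)$-minors of $\phi_q$. We may assume $s<q$ and $c\ge1$. The ideal $\fa$ is a quotient of $\bigwedge^{s+1}(\cD_q\otimes G)\otimes\bigwedge^{s+1}\overline V$. By \eqref{jets} it is $a$-bounded with $a=q(8+4m^2q)\le m^{10}+4m^4$. Since $c\le2m$, we have $a+4m^2(c-1)\le D$, and Theorem \ref{diffbez} applies.
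\end{proof}

\section{Optimal orbit closures and the B\'ezout inequality}\label{s:opt}

\subsection{Extending the tangent bundle}

Let $\cN\subset\cM$ be an orbit closure, and let $B_\cN\subset B$ be an irreducible subvariety mapping onto $\PP\cN$. Let $P_\cN\subset P$ be the closure of the bundle of lines in $T\cN$ over a dense open subset of $B_\cN$. Let $s$ be minimal with $P_\cN\subset J_s$, and let $R$ be an irreducible component of $J_s$ containing $P_\cN$. We write $R^{\rm nor}$ for its normalization.

\begin{prop}\label{key}
Suppose that $\cN$ is optimal in $\cM$. Then $T\cN$ is a block for $R^{\rm nor}$, at a general point of an irreducible subvariety of $R^{\rm nor}$ mapping onto $P_\cN$.
\end{prop}

\begin{proof}
Let $S$ be the normalization of the preimage of $R\setminus J_{s-1}$ in $\widehat P$, and let $S'\subset S$ be the part over the smooth locus of $R$. The flow preserves $S'$. Put $\bH=\bH_S=\bH_{R^{\rm nor}}$ and $\fh=\fh_S$. On the universal cover we have the monodromy-equivariant map
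\[ \Phi=(\omega,v,\cE):\widetilde S\to\mathcal X=H\times H\times\Gr(q-s,V).\]
It is an immersion on the preimage $\widetilde S'$ of $S'$, which is connected because $S$ is normal. Each $a\in\fh$ defines a vector field on $\mathcal X$. Let $\fn\subset\fh$ consist of those $a$ whose vector field is tangent to $\Phi$ at every point of $\widetilde S'$. This subspace is monodromy invariant, so it is an ideal. By (M1) it is an extension of a semisimple algebra by a subspace of $\fw$. Hence it is the Lie algebra of a connected normal algebraic subgroup $\mathbf N\subset\bH$.

\medskip\noindent\emph{Step 1: at every point of $\widetilde S$ we have}
\begin{equation}\label{inN}
dF(v)\in\fn\cdot F .
\end{equation}
This is an Ax--Lindemann argument, in the spirit of \cite{BT}. Let $p\in\widetilde S'$, and let $S_p\subset S'$ be the Zariski closure of its trajectory. The flow preserves $S_p$ and its singular locus, so $p$ lies over a smooth point of $S_p$. Replace $S_p$ by a finite \'etale cover of its smooth locus to which (M3) applies. Let $\bH_p,\fh_p,Q$ be the monodromy group, algebra and torsor. Transporting $(\omega,v,\cE)$ defines an $\bH_p$-equivariant algebraic map $\Psi:Q\to\mathcal X$.

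The horizontal lift of the trajectory is mapped by $\Psi$ into the line $\{(\omega+tv,v,\cE)\}$. The same is then true of its Zariski closure. By (M3), the fibres of $\Psi$ have local dimension at least $\dim\bH_p$ along this closure. The locus where this inequality holds is closed, $\bH_p$-invariant, and dominates $S_p$, so it is all of $Q$. Thus $d\Psi$ has rank at most $\dim S_p$ everywhere. It is injective on horizontal vectors, so the image of the vertical vectors lies in the image of the horizontal ones. In other words, $\fh_p$ is tangent to $\Phi$ at $p$.

A rational element of $\fh\setminus\fn$ is tangent to $\Phi$ only along a proper analytic subset of $\widetilde S'$. There are countably many such elements, and $\fh_p$ is defined over $\Q$. So $\fh_p\subset\fn$ for a dense set of $p$. For these $p$, (M2) applied to $S_p$ gives \eqref{inN}. Finally, $\fn\cdot F$ has constant dimension on $\check D_S$ because $\fn$ is an ideal. Hence \eqref{inN} extends to $\widetilde S$ by continuity.

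\medskip\noindent\emph{Step 2: a block containing $T\cN$.}
Choose a general point $p_0$ of an irreducible subvariety of $S$ dominating the preimage of $P_\cN$ in $\widehat P$. From now on $\omega,v,F,\cE$ and $T=T\cN$ are taken at $p_0$. We have $\fh_\cN\subset\fh$, and after rescaling $v$ we have $\langle\omega,v\rangle=1$. By Lemmas \ref{tangent} and \ref{blocks}, the span $T'$ of $\bH T$ is a block for $S$. We must show that $T'=T$.

By \eqref{taut} and \eqref{inN} there is $a\in\fn$ with $a\omega\equiv v$ modulo $F$, so $\langle\omega,a\omega\rangle=1$. By \eqref{bracket},
\[ \bigl[[a,\omega\odot\omega],\omega\odot\omega\bigr]=4\,\omega\odot\omega .\]
So $\fn$ contains $\omega\odot\omega$, and hence $u\odot u$ for all $u\in\bH\omega$. This orbit is open in $T'$. Therefore $T'\odot T'\subset\fn$.

Let $x,y\in T'$ satisfy $\langle x,v\rangle+\langle\omega,y\rangle=0$. A direct computation shows that
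\begin{equation}\label{b}
b=x\odot v-y\odot\omega+\langle\omega,y\rangle\,\omega\odot v-\tfrac12\langle v,y\rangle\,\omega\odot\omega-\tfrac12\langle\omega,x\rangle\,v\odot v\ \in\fn
\end{equation}
satisfies $b\omega=x$ and $bv=y$. If $x\in F$, the last term vanishes and each other term has a factor in $F$, so $b\in F^0\fg$.

\medskip\noindent\emph{Step 3: $T'$ is the tangent space of an orbit closure.}
Let $\Sigma\subset\mathcal X$ be the image under $\Phi$ of the germ of $\widetilde S$ at $p_0$. It is the graph of $\cE$ over an irreducible analytic germ $\Sigma_0\subset H\times H$. The vector fields of $\fn$ are tangent to $\Sigma$ on a dense subset, so their local flows preserve $\Sigma$ and $\Sigma_0$. Rescaling $v$ also preserves $\Sigma_0$. By \eqref{b}, $\Sigma_0$ contains a neighbourhood of $(\omega,v)$ in $T'\times T'$.

There are finitely many blocks, so $T'$ defines a local system on a finite \'etale cover of $S$. The condition $\omega\in T'$ is algebraic on this cover. The image of this locus in $\cM$ is constructible and contains the germ of $T'$ at $\omega$. Locally it lies in countably many subspaces of dimension $\dim T'$. Hence the Zariski closure $\cN'$ of that germ has dimension $\dim T'$. As $T'$ is real, analytic continuation shows that $\cN'$ is an orbit closure. It satisfies $\cN\subset\cN'\subset\cM$.

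By \eqref{inN}, the period map on the germ of $T'$ is tangent to the foliation of $\check D_S$ by $\mathbf N$-orbits. So it takes values in $\mathbf NF$. All its analytic continuations then take values in the Zariski closure of $\mathbf NF$, and this closure therefore contains $\check D_{\cN'}$. Hence $\fh_{\cN'}\cdot F\subset\fn\cdot F$.

\medskip\noindent\emph{Step 4: $\delta(\cN')\le\delta(\cN)$.}
Let $\theta\in\Theta_{\cN'}$. By Step 3 it is induced by some $a\in\fn$ with $a\omega\in F$. Subtracting the element \eqref{b} with $x=a\omega$ and $y=av$ does not change $\theta$, so we may assume $a\omega=av=0$. The flow of $a$ now fixes $(\omega,v)$ and preserves the graph $\Sigma$. Hence $a\cE\subset\cE$.

Let $\tau$ be the tensor of Lemma \ref{tensor} for $\fh_\cN$. The line $\omega+tv$ stays in $\cN$, so $\tau\in\cE$ by (M2). Thus $a\tau\in\cE\subset F^0V$, and the lemma gives $\theta\in\fh_\cN\cdot F$. So $\Theta_{\cN'}\subset\Theta_\cN$, and $\delta(\cN')\le\delta(\cN)$ by \eqref{defect}. By optimality $\cN'=\cN$, that is, $T'=T$.
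\end{proof}

\subsection{Proof of Theorem \ref{main}}

For each optimal $\cN$ of codimension $c$, and each component of the preimage of $\PP\cN$ in $M$, choose some $B$ and some $B_\cN\subset B$ mapping onto that component. It suffices to prove, for each $B$, that the subvarieties chosen in it satisfy
\begin{equation}\label{goal}
\sum\deg_{\kappa_1}B_\cN\le m^{30c}\deg_{\kappa_1}B .
\end{equation}
The theorem follows by summing over $B$ and dividing by the degree of $M\to\cM_{g,n}$.

The corresponding $P_\cN$ are distinct and have codimension $2c$ in $P$. Assign to each of them a pair $(s,R)$ as above. Fix one such pair, and let $c_1\le2c$ be the codimension of $R$. By Lemma \ref{blocks}(2), the blocks for $R^{\rm nor}$ form a finite \'etale cover of $R^{\rm nor}$ of degree at most $g$. Each component $R'$ of this cover carries a tautological local system $\cT\subset H$. Compactify $R'$ over $\overline P$ so that $\cT$ extends to a subbundle $\overline\cT\subset\overline H$, by taking the closure of its graph in a Grassmann bundle.

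The bundle $\overline H/\overline\cT$ is $1$-bounded, of rank at most $m$, and has numerically trivial determinant. Its dual is an exterior power twisted by the inverse determinant, so it is $m$-bounded. By Lemma \ref{extend}, the locus $\{\omega,v\in\cT\}\subset R'$ is defined by an ideal which is a quotient of
\[ (\overline H/\overline\cT)^\vee\otimes\bigl(L(-m\Delta)\oplus\cO(-1)\bigr).\]
This bundle is $(m+3m^2)$-bounded, hence $D$-bounded.

The map $R'\to P$ is finite, so period coordinates show that this locus has dimension at most $2\operatorname{rank}\cT-2$. By Proposition \ref{key}, each $P_\cN$ assigned to $(s,R)$ is the image of a subvariety of such a locus, with $\cT=T\cN$ along it. This subvariety has dimension $2\operatorname{rank}\cT-2$, so it is an irreducible component, of codimension $2c-c_1$ in $R'$. By Lemma \ref{bezout}, or trivially if $c_1=2c$, these $P_\cN$ have total degree at most $gD^{2c-c_1}\deg_AR$.

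We now sum over $R$ using Proposition \ref{jump}, and then over $s$ and $c_1$:
\[ \sum\deg_AP_\cN\le(q+1)(2c+1)\,g\,D^{2c}\deg_AP\le m^6D^{2c}\deg_AP .\]
Formula \eqref{degP} also holds for $P_\cN$ and $B_\cN$, with $e$ replaced by $e-c$. The factor $2^e\binom{2e}e$ shrinks by a factor of at most $8$ when $e$ decreases by one. Hence
\[ \sum\deg_{\kappa_1}B_\cN\le m^6(32m^{20})^c\deg_{\kappa_1}B .\]
Since $m\ge4$, this gives \eqref{goal}.\qed

\section{Absolute bounds and their sharpness}\label{s:abs}

\subsection{Two volume estimates}

\begin{lem}\label{upper}
The components of a stratum have total volume at most $m^{Cm}$.
\end{lem}

\begin{proof}
The projectivized stratum has codimension $g-1$ in $\cM_{g,n}$. It is the zero locus of the maximal minors of $\EE\to\pi_*(K_\pi|_{Z_\mu})$. The target is filtered by line bundles $\psi_i^j$ with $j\le2g-2$. By \eqref{nef}, the ideal of minors is $m^2$-bounded with respect to $\kappa_1$. Lemma \ref{bezout} on $\overline M$ bounds the total volume by $m^{2g}\int_{\Mbar_{g,n}}\kappa_1^N$, where $N=3g-3+n\le2m$.

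By Wolpert's theorems \cite{Wo}, this integral is $N!/(2\pi^2)^N$ times the volume of $\cM_{g,n}$ in Fenchel--Nielsen coordinates. Every surface in $\cM_{g,n}$ has a pants decomposition with lengths at most $Cm$ \cite[Ch. 5]{Bu}, and there are at most $(3m)!$ types of pants decomposition. So the latter volume is at most $(3m)!\,(Cm)^{2N}$.
\end{proof}

Intersection numbers on the stack $\Mbar_{g,n}$ are not integers, so to count orbit closures we need a lower bound as well.

\begin{lem}\label{lower}
If $Y\subset\Mbar_{g,n}$ is an integral closed substack meeting $\cM_{g,n}$, then $\deg_{\kappa_1}Y\ge g^{-Cg}$.
\end{lem}

\begin{proof}
Let $e=\dim Y$. Suppose $n>0$, and let $\pi$ be the map forgetting $z_n$. It is representable, and $\kappa_1=\pi^*\kappa_1+\psi_n$ with both terms nef. Keep only the term $\pi^*\kappa_1^e$ of $\kappa_1^e$ if $\dim\pi(Y)=e$, and only $\psi_n\,\pi^*\kappa_1^{e-1}$ otherwise. This gives $\deg_{\kappa_1}Y\ge\deg_{\kappa_1}\pi(Y)$. So we may assume $n=0$.

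The bundle $\EE_3=\pi_*K_\pi^3$ is nef \cite{Ko}, of rank $5g-5$ and first Chern class $\lambda+3\kappa_1$. Hence $G=(\EE_3^{\oplus3})^\vee\otimes\kappa_1^{\otimes4}$ is nef, and so is $60g\kappa_1-c_1(G)$. Let $Q$ be the bundle of lines in $\EE_3^{\oplus3}$ over $Y$. It has dimension $N\le18g$ and carries the nef class $h=\zeta+4\kappa_1$. The number $h^N$ is the top Segre number of $G$ on $Y$. It is one of the Schur polynomials occurring in $c_1(G)^e$, and these are non-negative \cite[\S8.3]{La}. Therefore
\[ h^N\le c_1(G)^e\cdot Y\le(60g)^e\deg_{\kappa_1}Y .\]

Put $k=6g-6$. The resultant of two sections of $K_\pi^3$ is the canonical section of the determinant of cohomology of their Koszul complex \cite{KM}. It has bidegree $(k,k)$ and takes values in a line bundle of class $9\kappa_1$. So the coefficients of the polynomial $(x,y)\mapsto\operatorname{Res}(s_1-xs_0,\,s_2-ys_0)$ are sections on $Q$ of a line bundle of class $2k\zeta+9\kappa_1$.

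A general triple $(s_0,s_1,s_2)$ maps $X$ birationally onto the plane curve defined by this polynomial. The sections therefore define a generically finite rational map from $Q$ to a projective space. Resolve it, and let $h'$ be the pullback of the hyperplane class. Then $h'^N\ge1/(84g)$ by the Hurwitz bound on the generic stabilizer. The class $2kh-h'$ is the sum of a nef and an effective class, so $(2kh)^N\ge h'^N$. Altogether
\[ \deg_{\kappa_1}Y\ge(84g)^{-1}(12g)^{-18g}(60g)^{-3g}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{absolute}}

Sum Theorem \ref{main} over $c\le m$. Part (1) follows from Lemma \ref{lower}, and part (2) follows by using Lemma \ref{upper} as well. Without marked points there are at most $2^{2g}$ strata of genus $g$, each with $m\le4g-3$. So part (3) follows from (2) and Proposition \ref{typical}.\qed

\subsection{Proof of Theorem \ref{sharp}}

Take a Teichm\"uller curve with Veech group $\Gamma$, and label its zeros to obtain a closed orbit $\cN$. Let $B$ be a component of the normalized preimage of $\PP\cN$ in $M$. By \cite{Mo1}, the Hodge bundle on the completion of $B$ has a direct summand of degree $|\chi(B)|/2$. The complement is nef, so $\area(B)\le4\pi\deg_\lambda B\le4\pi\deg_{\kappa_1}B$. The generic stabilizer of $\PP\cN$ has order at most $84g$. Summing over $B$ gives
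\[ \area(\mathbb H/\Gamma)\le336\pi g\vol(\cN).\]
By Theorem \ref{absolute}(3), it only remains to bound the total area from below.

Let $X_0$ be the double regular heptagon. It has genus $3$ and a single zero, and its Veech group $\Gamma_0$ is a lattice with cubic trace field \cite{Ve}. It is primitive, since any translation quotient has the same trace field and hence genus at least $3$. Let $g\ge7$ and $k=\lfloor(g-1)/2\rfloor$. Let $\mathcal S$ be the finite set of translation surfaces of genus $g$ that cover $X_0$ with degree $k$, branched at most over the zero. Each of them generates a Teichm\"uller curve of degree $3$, which is exceptional.

The fundamental group of $X_0$ minus its zero is free on standard generators $a_1,b_1,a_2,b_2,a_3,b_3$. Send $a_1$ to a fixed $k$-cycle, $a_2$ to an arbitrary permutation, and $b_1,b_2$ to the identity. Send $(a_3,b_3)$ to $(1,1)$ if $g$ is odd, and to $((12),(23))$ if $g$ is even. The monodromy around the zero is then trivial or a $3$-cycle, so the cover has genus $g$. The centralizer of a $k$-cycle has order $k$, so we obtain at least $(k-1)!$ non-isomorphic covers. A translation covering of $X_0$ is determined by the image of one outgoing horizontal separatrix, for which there are five choices. Hence $|\mathcal S|\ge(k-1)!/5$.

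A translation surface which is not a torus cover has a unique primitive quotient \cite[Thm. 2.6]{Mo2}. So a matrix carrying one element of $\mathcal S$ to another lies in $\Gamma_0$. The Teichm\"uller curves generated by $\mathcal S$ therefore correspond to the $\Gamma_0$-orbits in $\mathcal S$, and their Veech groups are the stabilizers. Their total area is at least
\[ \tfrac12|\mathcal S|\area(\mathbb H/\Gamma_0)\ge\tfrac1{10}(k-1)!\,\area(\mathbb H/\Gamma_0)=g^{g/2-o(g)} .\]
This completes the proof.\qed

\end{document}
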